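\documentclass[12pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\MV}{MV}
\begin{document}
\title{Factors of $f(X)-g(Y)$ of Bounded Gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
This paper determines, up to maps of degree bounded in terms of $d$, the
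equations $f(x)=g(y)$ which have infinitely many algebraic solutions of degree
at most $d$. Here $d$ is any positive integer, $f$ and $g$ are polynomials or
rational functions, and $f(X)-g(Y)$ may be reducible. Geometrically, the task
is to find the irreducible factors $q(X,Y)$ of $f(X)-g(Y)$ of bounded
\emph{gonality}, the gonality being the least degree of a nonconstant function
on the curve $q=0$. The classification of the finite simple groups is not used.

Earlier classifications concern factors of genus at most $1$, which have
gonality at most $2$. The quadratic factors were found by Bilu \cite{Bilu}, and
in every characteristic by Kulkarni, M\"uller and Sury \cite{KMS}. Bilu's
result is an ingredient of the theorem of Bilu and Tichy \cite{BT} on integral
solutions. Factors of genus at most $1$, which govern rational solutions, are
studied in \cite{AZ1,AZ2}, and for irreducible curves of large degree in
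\cite{KLW}. Zieve and his collaborators have announced a list for polynomials
\cite{Zieve}. Recently Behajaina, K\"onig and Neftin \cite{BKN} decided for
which polynomials $f(X)-g(Y)$ is reducible, and deduced the factors of genus
$0$ in the reducible case. We know of no earlier classification for solutions
of degree $d\ge2$, where curves of arbitrarily large genus occur.

Let $D_r$ be the Dickson polynomial with $D_r(z+1/z)=z^r+1/z^r$, so $D_1=X$.
Constant maps have degree $0$. The result for polynomials is
\begin{Theorem}\label{T:pol}
For each $d$ there is an effectively computable $B$ with the following
property. Let $f,g\in\CC[X]$ be nonconstant, and let $q$ be an irreducible
factor of $f(X)-g(Y)$ of gonality at most $d$. Then $f=\Phi\circ f_1$ and
$g=\Phi\circ g_1$ for polynomials $\Phi,f_1,g_1$, where $q$ divides
$f_1(X)-g_1(Y)$ and the pair $(f_1,g_1)$ is of one of four kinds.
\begin{itemize}
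\item[(a)] $f_1=D_r\circ u$ and $g_1=\pm D_r\circ v$, where $r\ge1$ and $u,v$
are polynomials with $\min(\deg u,\deg v)\le B$.
\item[(b)] $f_1=D_r\circ u$ and $g_1=\pm D_s\circ v$, where $r,s\ge1$ and $u,v$
are polynomials with $\max(\deg u,\deg v)\le B$.
\item[(c)] $f_1=u_1^ru_2^s$ and $g_1=v_1^rv_2^s$, where $r,s$ are coprime
integers, $u_i,v_i\in\CC(X)^\times$, and
\[1\le\deg u_1\deg v_2+\deg u_2\deg v_1\le B.\]
\item[(d)] On the smooth projective curves $\bar\cX$ and $\bar\cY$ given by
$U+1/U=f_1(x)$ and $V+1/V=g_1(y)$ there are functions $\xi$ and $\eta$ with
\[U=\xi^r\cdot(\psi\circ a),\qquad V=\eta^r\cdot(\psi\circ b).\]
Here $a\colon\bar\cX\to E$ and $b\colon\bar\cY\to E$ are morphisms to an
elliptic curve, $\psi$ is a function on $E$ with divisor $r(P)-r(O)$ for some
$r\ge1$ and $P\in E$, and
\[1\le(\deg a\deg g_1+\deg b\deg f_1)/r\le B.\]
\end{itemize}
Conversely, for each such pair all irreducible factors of $f_1(X)-g_1(Y)$ have
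gonality at most $6B^2$.
\end{Theorem}
The last three kinds have a common source, which also accounts for all rational
functions. A \emph{semiabelian surface} is a $2$-dimensional extension of an
abelian variety by a torus. By a factor of a rational function we mean a factor
of its numerator.
\begin{Theorem}\label{T:rat}
There is an effective absolute constant $c$ such that the following holds with
$B=\exp(cd^7)$. Let $f,g\in\CC(X)$ be nonconstant, and let $q$ be an
irreducible factor of $f(X)-g(Y)$ of gonality at most $d$, with function field
$\CC(x,y)$. Write $\CC(x)\cap\CC(y)=\CC(t)$. Then one of the following is true.
\begin{itemize}
\item[(a)] $q$ has degree at most $B$ in one of the two variables.
\item[(b)] There is a group $A$, which is $\Gm$ or an elliptic curve, and a
quotient map $\pi\colon A\to\PP^1$ by a finite group of automorphisms fixing
the origin, with the following property. Let $\pi(\tau)=t$, and let
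$U\colon\cX\to A$ and $V\colon\cY\to A$ be the normalizations of $A$ in
$\CC(x,\tau)$ and $\CC(y,\tau)$. Then there are a semiabelian surface $G$, a
homomorphism $\chi\colon G\to A$, and morphisms $\alpha\colon\cX\to G$,
$\beta\colon\cY\to G$, such that $U=\chi\circ\alpha$, $V=\chi\circ\beta$, and
\[\alpha-\beta\colon\cX\times\cY\to G\]
is dominant of degree at most $B$.
\end{itemize}
Conversely, (a) and (b) each imply that $q$ has gonality at most $6B$.
\end{Theorem}
In case (b) the curve $U=V$ is the preimage of the one-dimensional group
$\ker\chi$ under a map of bounded degree. The Diophantine consequence is
\begin{Theorem}\label{T:dio}
Let $K\subset\CC$ be a number field, and let $f,g\in K(X)$ be nonconstant.
Suppose that $f(x)=g(y)$ has infinitely many solutions with $[K(x,y):K]\le d$.
Then some irreducible factor of $f(X)-g(Y)$ satisfies the conclusion of Theorem
\ref{T:rat}, and for polynomials that of Theorem \ref{T:pol}, with $2d$ in
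place of $d$. Conversely, either conclusion implies that there are infinitely
many solutions of degree at most $6B^2$ over some finite extension of $K$.
\end{Theorem}
\begin{Remark}
The following examples show what (c) and (d) of Theorem \ref{T:pol} look like.

(c). For coprime $r,s\ge1$, the equation $x^r(x-1)^s=y^r(y^2+1)^s$ is solved by
\[x=w^sy,\qquad y^2-w^{r+s}y+w^r+1=0.\]
The discriminant $w^{2r+2s}-4w^r-4$ is squarefree, because a multiple root
would be an algebraic integer with $w^r=-(2r+2s)/(r+2s)$. So the curve has
genus $r+s-1$, and yet each $w\in\ZZ$ gives a solution in algebraic integers of
degree at most $2$.

(d). Let $P\in E$ have order $r\ge2$, and let $x$ be a function with polar
divisor $(O)+(P)$. Scale $\psi$ so that its norm to $\CC(x)$ is $1$. Then
$\psi+1/\psi=f_1(x)$, where $f_1$ is a Zolotarev polynomial of degree $r$. Let
$a$ be the identity. One may take $g_1=D_r$ with $b$ constant, or $g_1=\pm f_1$
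with $b=a$. The quotient in (d) is $1$ and $2$, respectively.
\end{Remark}
As in \cite{KMS}, we start from the Galois closure of $\CC(x,y)/\CC(t)$. For a
quadratic factor its group acts on a polygon, and in general it acts on an
edge-transitive graph. An isoperimetric inequality for this graph yields $A$
and $\pi$. At that point the genus gives no further information, and we
construct $G$, in the main case as a quotient of a product of generalized
Jacobians.

\section{Preparation}
Curves are smooth and irreducible. Genus and gonality refer to the projective
model, which is marked by a bar. The \emph{total ramification} of a map of
curves is $\sum(e_p-1)$, where the $e_p$ are the ramification indices.
Gonality does not increase on passing to a subfield.

Castelnuovo's inequality \cite[Theorem 3.11.3]{St} says that a function field
generated by two subfields of indices $n_1,n_2$ and genera $g_1,g_2$ has genus
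at most $n_1g_1+n_2g_2+(n_1-1)(n_2-1)$. The next lemma is known, compare
\cite{Ta,Po}.
\begin{Lemma}\label{L:stable}
Let $\Delta$ be a finite group of automorphisms of a function field of gonality
at most $e$. Then there is a $\Delta$-stable subfield of index at most $e$ and
genus at most $(e-1)^2$.
\end{Lemma}
\begin{proof}
Let $z$ have degree at most $e$, and adjoin its $\Delta$-conjugates to $\CC(z)$
one at a time. In each field of this chain, the conjugates adjoined so far have
the same degree $k\le e$. We claim that the genus is at most $(k-1)^2$. If the
next step has degree $j$, then by induction the new genus is at most
$j(k-1)^2+(j-1)(jk-1)\le(jk-1)^2$.
\end{proof}
The following proof uses the averaging argument of \cite{BS,CS}.
\begin{Lemma}\label{L:iso}
Let a group act transitively on the $N$ edges of a connected bipartite graph
with valencies $m$ and $n$. Split the vertices into two sets, joined by
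$k<mn/24$ edges. Then one of the two sets meets at most $25k$ edges.
\end{Lemma}
\begin{proof}
Let $S$ consist of the edges inside one of the sets, chosen such that
$\abs S\le N/2$. We show $\abs S\le24k$, and may assume $S\ne\emptyset$.
Distances between edges are measured in the line graph. A ball of radius $2$
has at least $mn$ elements. Put $j=\lceil2\abs S/mn\rceil$ and $r=5j-3$. By
placing disjoint balls of radius $2$ along a geodesic, we see that a ball of
radius $r$ has at least $\min(N,jmn)\ge2\abs S$ elements.

Fix such a ball with center $e_0$, and a shortest path from $e_0$ to each of
its elements $e$. Choose $e$ and a group element $\gamma$ uniformly at random.
With probability at least $\abs S/2N$ we have $\gamma e_0\in S$ and
$\gamma e\notin S$. In this event the image of the path contains one of the $k$
joining edges, which happens with probability at most $rk/N$. Hence
$\abs S\le2rk\le4k+20k\abs S/mn\le4k+\frac56\abs S$.
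\end{proof}
\begin{Definition}\label{D:graph}
A \emph{reduced pair} consists of transcendentals $x,y$ with
$\CC(x)\cap\CC(y)=\CC(t)$, where $t=f(x)=g(y)$ for nonconstant $f,g\in\CC(X)$.
Let $m$, $n$ and $N$ be the degrees of $\CC(x,y)$ over $\CC(x)$, $\CC(y)$ and
$\CC(t)$. So $N=m\deg f=n\deg g$, $\deg g\ge m$, and $N\ge mn$. Let $R$ be the
sum of the total ramifications of $\CC(x,y)$ over $\CC(x)$ and over $\CC(y)$.

Let $\Omega$ be the Galois closure of $\CC(x,y)/\CC(t)$, with group $\cG$. The
\emph{graph} of the pair has two disjoint sets of vertices, the conjugates of
$x$ and the conjugates of $y$. Its edges are the $N$ conjugates of $(x,y)$.
\end{Definition}
The $x$-vertices have valency $m$, and the $y$-vertices have valency $n$. The
graph is connected, since the stabilizers of $x$ and $y$ generate $\cG$.

For each place $P$ of $\CC(t)$ let $\sigma_P$ generate an inertia group over
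$P$, and let $\ell_P(w)$ be the length of the $\sigma_P$-orbit of a vertex or
edge $w$. The orbits correspond to the places over $P$ of $\CC(x)$, $\CC(y)$
and $\CC(x,y)$, and their lengths are the ramification indices. The
\emph{$P$-type} of a vertex $w$ is $\ell_P(w)$ if this number is at most $6$,
and $\infty$ otherwise. Let $k_P$ be the number of edges whose ends have
different $P$-types. Since $\ell_P(e)$ is a multiple of $\ell_P(a)$ and
$\ell_P(b)$ for an edge $e=(a,b)$, we get
\begin{equation}\label{E:R}
R=\sum_P\sum_{e=(a,b)}\Bigl(\frac1{\ell_P(a)}+\frac1{\ell_P(b)}
-\frac2{\ell_P(e)}\Bigr)\ge\frac1{42}\sum_Pk_P.
\end{equation}
\begin{Definition}
Suppose that a type $\nu_P\in\{1,\dots,6,\infty\}$ has been chosen for each
$P$. An \emph{exception} is a pair $(P,w)$, where $w$ is a vertex whose
$P$-type is not $\nu_P$. We speak of $x$-exceptions and $y$-exceptions. Let
$\cN$ be the normal subgroup of $\cG$ generated by the $\sigma_P^{\nu_P}$ with
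$\nu_P\ne\infty$.
\end{Definition}
Nearly uniform ramification of the following sort also appears in the work on
small genus \cite{KLW,NZ}.
\begin{Lemma}\label{L:sig}
Suppose that there are at most $\kappa$ $y$-exceptions and at most $\kappa'$
$x$-exceptions, and that $\deg g>420(\kappa+2)$. Then the $\nu_P\ne1$ form one
of the signatures
\[(\infty,\infty),\ (2,2,\infty),\ (2,2,2,2),\ (3,3,3),\ (2,4,4),\ (2,3,6).\]
There is a map $\pi\colon A\to\PP^1$ of degree at most $6$, a quotient map as
in Theorem \ref{T:rat}(b), which omits the $P$ with $\nu_P=\infty$ and has
ramification index $\nu_P$ over every other $P$. The corresponding maps $U$ and
$V$ have total ramification at most $6\kappa'$ and $6\kappa$.
\end{Lemma}
\begin{proof}
Let $s$ be the number of $P$ with $\nu_P=\infty$, and let $T$ be the sum of
$1-1/\nu_P$ over the other $P$. The Riemann--Hurwitz formula for $g$ reads
$\sum_P\sum_b(1-1/\ell_P(b))=2\deg g-2$, where $b$ runs through the
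$y$-vertices. Thus
\[T+6s/7\le2\le T+s\]
holds up to an error of at most $(\kappa+2)/\deg g<1/420$. All terms lie in
$\frac1{420}\ZZ$, so it holds exactly. This leaves $s=0$ and $T=2$, or $s=1$
and $1\le T\le8/7$, or $s=2$ and $T\le2/7$, and the list follows. The existence
of $\pi$ is classical, with $A=\Gm$ for the first two signatures and $A$
elliptic for the others.

By Abhyankar's lemma, $U$ can ramify only above places of $\CC(x)$ which
correspond to orbits of exceptions. An orbit of length $\ell$ gives at most $6$
points of $\cX$, each of index at most $\ell$ over $A$. The same applies to
$V$.
\end{proof}
\begin{Proposition}\label{P:graph}
Let $x,y$ be a reduced pair such that $\CC(x,y)$ has gonality at most $d$, and
$n\ge m\ge10^7d^2$. Put $\kappa=8400d$. Then the $\nu_P$ can be chosen as
follows.
\begin{itemize}
\item[(a)] The hypotheses of Lemma \ref{L:sig} hold with $\kappa'=\kappa n/m$.
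\item[(b)] If $n>48d^2m$, then the orbits of $\cN$ on the $y$-vertices have
length at most $d$.
\end{itemize}
\end{Proposition}
\begin{proof}
(a) Let $z$ be a nonconstant function of degree at most $d$, and put
$e=[\CC(x,y):\CC(x,z)]\le d$. By Castelnuovo's inequality, $\CC(x,z)$ has genus
at most $(d/e-1)(m/e-1)$. So its total ramification over $\CC(x)$ is at most
$2dm$. A second application, to $\CC(x,z)$ and $\CC(y)$, bounds the genus of
$\CC(x,y)$ by $(d-1)(m+n)$. Thus $R\le8dn$, and \eqref{E:R} gives
$\sum k_P\le336dn<mn/50$.

Fix $P$, and apply Lemma \ref{L:iso} to each of the seven sets of vertices of a
given $P$-type and its complement. If the set itself were the small side each
time, then $N\le50k_P<mn$, which is false. So there is $\nu_P$ such that the
vertices of the other types meet at most $25k_P$ edges. Now
$\sum25k_P\le\kappa n$, and division by the valencies bounds the exceptions.
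Also $\deg g\ge m>420(\kappa+2)$.

(b) View the edges as embeddings of $\CC(x,y)$ into $\Omega$, and put two edges
into the same block if they agree on $\CC(x,z)$. A block consists of $e\le d$
edges with a common $x$-vertex. Let $\gamma=\sigma_P^{\nu_P}$. Consider the
blocks which are moved by $\gamma$ although their $x$-vertex has type $\nu_P$.
They belong to places of $\CC(x,z)$ of some index $j\ge2$ over $\CC(x)$, and
such a place accounts for $j\nu_P\le12(j-1)$ blocks. So there are at most
$24dm$ of them.

Hence for each $y$-vertex $b$, all but at most $\kappa n/m+24dm<n/d$ neighbors
$a$ of $b$ have the property that $(a,\gamma b)$ is an edge in the block of
$(a,b)$. The same holds for the conjugates of $\gamma$. If an orbit of $\cN$
had more than $d$ elements, we would find distinct $b_0,\dots,b_d$ such that
each $b_i$ with $i\ge1$ is the image of an earlier one under one of these
generators of $\cN$. Some neighbor $a$ of $b_0$ avoids the $d$ sets of bad
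vertices. Then the $d+1$ edges $(a,b_i)$ lie in one block, a contradiction.
\end{proof}
We now need degrees on a semiabelian variety $J$, an extension of an abelian
variety $J_0$ by $\Gm^r$. Let $\bar J$ be the associated $(\PP^1)^r$-bundle
over $J_0$. Translations extend to $\bar J$, and so do invariant vector fields.
Let $\Theta$ be ample on $J_0$, and let $L$ be the sum of the reduced divisor
$\bar J\setminus J$ and the pullback of $3\Theta$. Then $L$ is very ample.
Indeed, it is very ample on the fibers, and its direct image is a direct sum of
line bundles algebraically equivalent to $3\Theta$, which are very ample by the
theorem of Lefschetz. The degree of a subvariety of $J$ is the $L$-degree of
its closure. It is invariant under translation.

For a rational map $\gamma$ from a projective curve to $J$ put
$\abs\gamma=\deg\gamma^*L$. Near a point $p$ with local parameter $s$ we have
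$\gamma(s)=\mu(s)+\gamma_0(s)$, where $\gamma_0$ is regular at $p$ and
$\mu=\ord_p\gamma\in\ZZ^r$ is a homomorphism $\Gm\to\Gm^r$. Then
\[\abs\gamma=\sum_p\lVert\ord_p\gamma\rVert_1+3\deg\gamma^*\Theta.\]
The first term is a seminorm in $\gamma$, and the second is a nonnegative
quadratic form. Therefore
\begin{equation}\label{E:quad}
\abs{k(\gamma-\gamma')}\le2k^2(\abs\gamma+\abs{\gamma'})\qquad(k\in\ZZ).
\end{equation}
The next lemma adapts the differentiation method of \cite{EKL,Na}.
\begin{Lemma}\label{L:sesh}
Let $\gamma_i$ be finitely many nonconstant rational maps from projective
curves to $J$, such that $\gamma_i$ takes the value $0$ in at least
$\abs{\gamma_i}/\lambda$ points. Let $H$ be the connected subgroup generated by
their images, and $k=\dim H$. Then $\deg H\le(k\lambda)^k$.
\end{Lemma}
\begin{proof}
Suppose not. For large $l$, the forms of degree $l$ cut out on $H$ a space of
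dimension $(\deg H+o(1))l^k/k!$. Thus there is a form $F$ of degree $l$ whose
restriction to $H$ is not zero, but vanishes at $0$ to an order greater than
$k\lambda l$.

Suppose that $F|_H$ has order $\mu$ at $p$, and let $\mu'$ be its least order
on the image of $p+\gamma_i$. Some product of $\mu'$ invariant vector fields of
$H$, applied to $F$ in local trivializations, gives functions which do not
vanish identically on this image. All lower derivatives do vanish there. So by
the Leibniz rule these functions glue to a nonzero section of
$(p+\gamma_i)^*(lL)$, a line bundle of degree $l\abs{\gamma_i}$. This section
vanishes to order at least $\mu-\mu'$ wherever $\gamma_i=0$. Hence
$\mu'\ge\mu-\lambda l$.

A sum of $k$ of the images, with repetitions allowed, is dense in $H$, because
each partial sum which is not dense gains a dimension from a suitable further
summand. Applying the last inequality $k$ times, we find that $F$ vanishes on
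this dense set, a contradiction.
\end{proof}
The following proposition is the main step. The idea to take differences of
points in the fibers of a function of small degree comes from Lazarsfeld's
bound for the Seshadri constant of a Jacobian \cite{La}. For an integer
$\rho\ge1$ put
\[\eps=\frac1{1000\rho^5},\qquad\lambda=\frac{24\rho^2(\rho!)^2}{\eps},\qquad
B_0(\rho)=72\rho^2(4\rho\lambda)^{4\rho}.\]
\begin{Proposition}\label{P:main}
Let $A$ be $\Gm$ or an elliptic curve. Let $U\colon\cX\to A$ and
$V\colon\cY\to A$ be finite morphisms of curves, each of total ramification at
most $\rho$. Let $\cC$ be the normalization of a component of $U=V$ in
$S=\cX\times\cY$, of degrees $m$ over $\cX$ and $n$ over $\cY$. Put $M=m+n$.
Suppose that $\cC$ has gonality at most $\rho$, and that
\[B_0(\rho)<M\le\rho\min(m,n).\]
Then there are $G,\chi,\alpha,\beta$ as in Theorem \ref{T:rat}(b), with
$\deg(\alpha-\beta)\le B_0(\rho)$.
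\end{Proposition}
\begin{proof}
If $\cX$ has genus $g_0$ and $s$ punctures, then $2g_0+s\le\rho+2$. Let
$J_\cX$ be its generalized Jacobian with respect to the reduced divisor of the
punctures \cite{Se}. This is a semiabelian variety of dimension at most
$\rho+1$, whose invariant forms correspond to the forms on $\bar\cX$ with at
most simple poles at the punctures and no other poles. As $g_0\ge1$ or
$s\ge2$, the canonical map $\iota_\cX\colon\cX\to J_\cX$ is a closed embedding.
With the theta divisor and the usual coordinates on the torus we have
$\abs{\iota_\cX}\le3g_0+2s\le6\rho$. The same holds for $\cY$.

Put $J=J_\cX\times J_\cY$, and embed $S$ by $\iota=(\iota_\cX,\iota_\cY)$. Then
$\dim J\le4\rho$, $\deg S\le72\rho^2$, and $\iota(\cC)$ has degree between $M$
and $6\rho M$. There is a surjective homomorphism $F\colon J\to A$ such that
$F\circ\iota$ equals $U-V$ up to a constant. It is constant on $\iota(\cC)$.

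\medskip\noindent\emph{Step 1. A subgroup of $\ker F$ of bounded degree.}
Let $z\colon\bar\cC\to\PP^1$ be nonconstant of degree at most $\rho$. Let
$\Gamma$ run through the normalized components of
$\bar\cC\times_{\PP^1}\bar\cC$ other than the diagonal. There are fewer than
$\rho$ of them, and their projections $p_1,p_2$ have degree at most $\rho$.
Call $\Gamma$ \emph{heavy} if $p_1=p_2$ in at least $\eps M$ of its points. Put
\[\gamma_\Gamma=\rho!\,(\iota\circ p_1-\iota\circ p_2).\]
This map vanishes at every point with $p_1=p_2$. That is clear if the common
value $p$ lies in $\cC$. If $p$ is a puncture, choose a local parameter $s$
such that $s^e$ is a local parameter of $\PP^1$ at $z(p)$. Then $\Gamma$ is
given locally by $s\mapsto(s,\zeta s)$ with $\zeta^e=1$. So
$\iota\circ p_1-\iota\circ p_2$ takes the value $(\ord_p\iota)(\zeta^{-1})$,
which is killed by $\rho!$. By \eqref{E:quad} we have
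$\abs{\gamma_\Gamma}\le24\rho^2(\rho!)^2M=\lambda\eps M$.

Each puncture $p$ of $\cC$ lies over a pair of punctures of $\cX$ and $\cY$. By
Abhyankar's lemma this pair determines the indices $e_1,e_2$ of $p$ over
$\bar\cX$ and $\bar\cY$. Call $p$ \emph{heavy} if at least $\eps M$ punctures
lie over the same pair. Then $e_1+e_2\le1/\eps$, so the homomorphism
$\gamma_p=\ord_p\iota\colon\Gm\to J$ satisfies
$\abs{\gamma_p}=2\lVert\ord_p\iota\rVert_1\le12\rho/\eps\le\lambda$. At most
$(\rho+2)^2\eps M\le9\rho^2\eps M$ punctures are not heavy.

Let $H$ be generated by the images of the $\gamma_\Gamma$ and $\gamma_p$ for
heavy $\Gamma$ and $p$. Since $F\circ\iota$ is constant on $\cC$, we have
$H\subseteq\ker F$. Lemma \ref{L:sesh} gives $\deg S\deg H\le B_0(\rho)$. By
B\'ezout's inequality \cite[Example 8.4.2]{Fu}, the degrees of the components
of the intersection of $S$ with any coset of $H$ add up to at most $B_0(\rho)$.

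Put $G=J/H$, and let $\chi\colon G\to A$ be induced by $F$. Suitable translates
$\alpha$ and $\beta$ of the maps induced by $\iota_\cX$ and $-\iota_\cY$
satisfy $\chi\circ\alpha=U$ and $\chi\circ\beta=V$. If $\dim G=1$, then
$\iota(\cC)$ is a component of the intersection of $S$ with a coset of $H$,
contrary to $M>B_0(\rho)$. So $\dim G\ge2$. It remains to show that $\dim G=2$
and that $\alpha-\beta$ is dominant. B\'ezout's inequality then bounds the
degree.

\medskip\noindent\emph{Step 2. The forms of $G$ come from a curve of small
genus.}
Let $W$ be the space of invariant forms of $G$, pulled back to $S$. It has
dimension $\dim G$. The functions $h$ on $\cC$ with $h\circ p_1=h\circ p_2$ on
all heavy $\Gamma$ form a field containing $z$. Let $Z$ be its projective
model. For $\theta\in W$ and heavy $\Gamma$ we have $p_1^*\theta=p_2^*\theta$,
because $\gamma_\Gamma$ maps to $H$. So $\theta|_\cC/dz$ lies in $\CC(Z)$, and
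$\theta|_\cC$ comes from a form on $Z$. The poles of $\theta|_\cC$ are simple
and lie at punctures. At a heavy puncture $p$ the residue vanishes, because
$\gamma_p$ maps to $H$.

Suppose that $Z\to\PP^1$ ramifies at the image of $p\in\bar\cC$. Choose $s$ and
$e$ as above, and let $\zeta$ be a primitive $e$th root of unity. Not all
functions on $Z$ are invariant under $s\mapsto\zeta s$. So the branch
$(s,\zeta s)$ gives a point with $p_1=p_2=p$ on a component which is not heavy.
Hence $Z\to\PP^1$ ramifies in at most $\rho\eps M$ points, and the canonical
divisor of $Z$ has degree at most $\rho^2\eps M$. Altogether, the forms in $W$
give sections of one line bundle on $Z$ of degree at most
\[\Lambda=10\rho^2\eps M.\]

\medskip\noindent\emph{Step 3. The dimension of $G$.}
Let $\omega_\cX$ and $\omega_\cY$ be the pullbacks of a nonzero invariant form
of $A$, with dual vector fields $\partial_\cX$ and $\partial_\cY$. Then
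$\omega=\omega_\cX-\omega_\cY$ lies in $W$. Its kernel is spanned by
$\partial=\partial_\cX+\partial_\cY$, which is tangent to $\cC$. Each
$\theta\in W$ has the form $a\omega_\cX+b\omega_\cY$, with functions $a$ on
$\cX$ and $b$ on $\cY$ of degree at most $\rho$. We have $a+b=0$ only if
$\theta\in\CC\omega$. For any other $\theta$ we get $\theta\wedge\omega\ne0$.
So $\alpha-\beta$ is dominant if $\dim G=2$.

Let the \emph{height} of a function on $S$ be its degree as a function on
$\bar\cY$ over the field $\CC(\cX)$. It is subadditive for sums, products and
quotients. Over that field $\cC$ is a point of degree $m>20\rho$. Therefore
\begin{equation}\label{E:height}
\text{a function}\ne0\text{ of height}<m\text{ has no zero or pole along }\cC.
\end{equation}
Suppose that $\omega,\theta_1,\theta_2\in W$ are linearly independent, with
$\theta_i=a_i\omega_\cX+b_i\omega_\cY$. Put
\[h=\frac{a_1+b_1}{a_2+b_2},\qquad h'=\frac{\partial h}{a_2+b_2}.\]
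By \eqref{E:height}, no nontrivial linear combination of $a_1+b_1$ and
$a_2+b_2$ vanishes on $\cC$. So $h$ is not constant on $\cC$, and $h'\ne0$. The
functions $\partial_\cY b_i$ have degree at most $3\rho$. Thus $h$, $h'$ and
$\partial_\cX h$ have heights at most $2\rho$, $11\rho$ and $4\rho$.

On $\cC$ we have $h=\theta_1/\theta_2$ and $h'=dh/\theta_2$. By Step 2 these
are functions on $Z$ of degrees at most $\Lambda$ and $3\Lambda$. Hence on
$\cC$ they satisfy a nontrivial polynomial relation $Q(h,h')=0$, of degree at
most $3\Lambda$ in $h$ and $\Lambda$ in $h'$. As a function on $S$, $Q(h,h')$
has height at most $17\rho\Lambda<\min(m,n)$. By \eqref{E:height} it vanishes
identically, so $dh\wedge dh'=0$ on $S$.

It follows that $\eta=dh/h'$ and $h\eta$ are closed forms on $S$. They take the
same values on $\partial$ as $\theta_2$ and $\theta_1$. So
\[\theta_1-h\eta=c_1\omega,\qquad\theta_2-\eta=c_2\omega,\]
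where $c_1=a_1-h\,\partial_\cX h/h'$ and $c_2=a_2-\partial_\cX h/h'$ have
height at most $17\rho$. The left hand sides are closed, hence
$dc_i\wedge\omega=0$, that is $\partial c_i=0$. By \eqref{E:height} the $c_i$
have no pole along $\cC$. So they are constant on $\cC$, and by
\eqref{E:height} again they are constant on $S$. Now
$\theta_1-c_1\omega=h(\theta_2-c_2\omega)$ means
\[a_1-c_1=h(a_2-c_2),\qquad b_1+c_1=h(b_2+c_2).\]
As $\theta_2\ne c_2\omega$, one of the two brackets is not zero. Thus $h$ is a
function on $\cX$ or on $\cY$, and its degree on $\cC$ is at least $\min(m,n)$.
But this degree is at most $\rho\Lambda<\min(m,n)$. This contradiction shows
$\dim G=2$.
\end{proof}
Finally we treat polynomials in case (a) of Theorem \ref{T:rat}. This is needed
only for Theorem \ref{T:pol}, and it rests on two known results.

The first is due to DeVos and Mohar \cite[Theorem 1.9]{DM}. In a finite
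connected vertex-transitive graph of diameter at least $31(k+1)^2$, let $S$ be
a connected set of at most half of the vertices, with at most $k$ neighbors
outside $S$. Then either $\abs S\le2k^3+k^2$, or the vertices fall into blocks
of size at most $k/2$, which are arranged in a circuit preserved by all
automorphisms.

The second is Jordan's theorem \cite[Theorem 3.3D]{DiM}. If a nontrivial
element of a primitive group moves at most $\kappa$ points, then the group
contains the alternating group, or its degree is effectively bounded in terms
of $\kappa$.
\begin{Proposition}\label{P:small}
Let $x,y$ be a reduced pair with polynomials $f,g$. Then, after a linear change
of $t$, we have $f=D_k\circ u$ and $g=\pm D_k\circ v$ for some $k\ge1$ and
polynomials $u,v$, where $\deg v$ is effectively bounded in terms of $m$.
\end{Proposition}
\begin{proof}
In this proof, bounded means effectively bounded in terms of $m$. We begin with
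a reduction in the manner of Fried \cite{Fried}. The element $\sigma_\infty$ is
transitive on both sets of vertices, and $\sigma_\infty^{\deg g}$ fixes all
$y$-vertices. So there are at most $\deg g$ classes of $x$-vertices with the
same neighbors. These classes are blocks for $\cG$, and correspond to a field
$\CC(x_0)$ with $x_0\in\CC[x]$. Replacing $x$ by $x_0$ does not change $m$, and
achieves $\deg f\le\deg g$. So we may assume $n\le m$. Then $R\le4m^2$ by
Castelnuovo's inequality. If $N$ is bounded we take $k=1$, so we assume that
$N$ is large. Then the line graph has large diameter.

We claim that $\cG$ has a normal subgroup $\cN_0$ with bounded orbits on the
vertices, such that $\cG/\cN_0$ is cyclic or dihedral. If the line graph has an
invariant circuit of blocks of size at most $21R$, we take the kernel of the
action on this circuit.

Otherwise we apply the theorem of DeVos and Mohar to the line graph. Fix $P$
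and a $P$-type. Take the edges with both ends of this type, or those with no
end of this type, whichever are fewer. This set has at most $k_P\le42R$
neighbors and at most $2k_P$ components, so its size is bounded. As $N$ is
large, all but boundedly many vertices have the same $P$-type $\nu_P$. All
vertices do if $k_P=0$. By \eqref{E:R} the number $\kappa$ of exceptions is
bounded. Lemma \ref{L:sig} applies, and $\nu_\infty=\infty$. So the signature
is $(\infty,\infty)$ or $(2,2,\infty)$, and $\cG/\cN$ is cyclic or dihedral.

Let $\cN$ act on a nontrivial orbit of vertices, and choose $l\ge2$ blocks on
which the action is primitive. The generators of $\cN$ move at most $\kappa$
vertices each, and one of them moves a block. So the blocks have size at most
$\kappa$. By Jordan's theorem, $l$ is bounded or the action contains the
alternating group. In the latter case each prime $p$ with $\max(\kappa,2)<p<l$
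divides the order of a vertex stabilizer. But an element of prime order $p>m$
which fixes a vertex also fixes its neighbors, hence the whole graph. So $l$ is
bounded in any case, and $\cN_0=\cN$ proves the claim.

Intersecting $\CC(x)$ and $\CC(y)$ with the fixed field of $\cN_0$ gives
$f=f_0\circ u$ and $g=g_0\circ v$, with polynomials $u,v$ of bounded degree.
The degrees $r$ of $f_0$ and $s$ of $g_0$ are large. If $\cG/\cN_0$ were
cyclic, then $\CC(u(x))$ and $\CC(v(y))$ would be linearly disjoint over
$\CC(t)$, and $s\le m\deg u$ would be bounded. So $\cG/\cN_0$ is dihedral, and
the monodromy group of $f_0$ is dihedral of order $2r$.

A reflection contributes at least $r/2-1$ to the total ramification of $f_0$,
and a nontrivial rotation at least $r/2$. The finite branch points contribute
$r-1$, and they include a positive even number of reflections. So there are
just two of them, both reflections, and $f_0$ is $D_r$ up to linear changes.
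These two points are the branch points of the fixed field of the rotations in
$\cG/\cN_0$, so they are the same for $g_0$. Thus we may assume $f_0=D_r$ and
$g_0=\pm D_s$. Put $k=\gcd(r,s)$. The ramification at infinity shows
$s/k\le m\deg u$. We conclude with $D_r=D_k\circ D_{r/k}$ and
$D_s=D_k\circ D_{s/k}$.
\end{proof}

\section{Proof of the Theorems}
\subsection{Proof of Theorem \ref{T:rat}}
The element $f(x)=g(y)$ lies in $\CC(t)$, so $f=\Phi\circ f_1$ and
$g=\Phi\circ g_1$ with $t=f_1(x)=g_1(y)$. We replace $f,g$ by $f_1,g_1$ and use
the notation of Definition \ref{D:graph}. Here $m$ and $n$ are the degrees of
$q$ in $Y$ and $X$. Suppose that (a) fails. By symmetry let $n\ge m>B$.

Proposition \ref{P:graph} and Lemma \ref{L:sig} provide $A$ and $\pi$. Let
$\cC$ be the normalization of $A$ in $\CC(x,y,\tau)$. It is the normalization
of a component of $U=V$, and has gonality at most $6d$. Its degrees over $\cX$
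and $\cY$ lie in $[m/6,m]$ and $[n/6,n]$.

First let $n\le48d^2m$. Then $U$ and $V$ have total ramification at most
$\rho=288\kappa d^2$, where $\kappa=8400d$. We have
$\log B_0(\rho)=O(\rho^2\log\rho)=O(d^7)$. So for large $c$ all hypotheses of
Proposition \ref{P:main} hold, and we obtain (b).

Now let $n>48d^2m$. By Proposition \ref{P:graph}(b), the field
$F_0=\CC(y)\cap\Omega^{\cN}$ has index at most $d$ in $\CC(y)$. Its
ramification indices over $P$ divide $\nu_P$ whenever $\nu_P\ne\infty$. By
Abhyankar's lemma $F_0(\tau)$ is unramified over $A$. Thus
$V=\varphi\circ V'$ with an isogeny $\varphi\colon A'\to A$ and $\deg V'\le d$.

Let $\cX'$ be the component of $\cX\times_AA'$ to which $\cC$ maps, with
projection $U'\colon\cX'\to A'$. It is an unramified Galois cover of $\cX$. Its
group is a subgroup $\Delta$ of $\ker\varphi$ of order at least $m/6d$, and its
gonality is at most $6d$. Lemma \ref{L:stable} gives a $\Delta$-equivariant map
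$h\colon\bar\cX'\to Z$ of degree at most $6d$, where $Z$ has genus less than
$(6d)^2$. On $Z$ the group $\Delta$ induces an abelian group of order at least
$m/(6d)^2>84(6d)^2$. By the Hurwitz bound, $Z$ has genus at most $1$.

If $Z$ has genus $1$, then $\Delta$ acts by translations, because any other
automorphism has a centralizer of order at most $24$. In this case put $A''=Z$.
If $Z=\PP^1$, we may assume that $\Delta$ acts by multiplication with roots of
unity, and put $A''=\Gm$. The points over $0$ and $\infty$ then lie in orbits
of length at most $6d$. They are not in $\cX'$, where $\Delta$ acts freely. So
in both cases $h$ maps $\cX'$ to $A''$, on which $\Delta$ acts through a
homomorphism $j\colon\Delta\to A''$. Put
\[G=(A''\times A')/\{(j(\delta),\delta):\delta\in\Delta\}.\]
The map $(h,U')$ descends to $\alpha\colon\cX=\cX'/\Delta\to G$. Let $\beta$ be
induced by $(0,V')$, and $\chi$ by $\varphi$. Then $\chi\circ\alpha=U$ and
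$\chi\circ\beta=V$. The map $\alpha-\beta$ is the quotient of
$(h,U'-V')\colon\cX'\times\cY\to A''\times A'$ by free actions of $\Delta$. So
it is dominant of degree $\deg h\deg V'\le6d^2$, and (b) holds.

For the converse only (b) needs an argument. The map $\alpha-\beta$ sends $\cC$
into a component of $\ker\chi$, which has gonality at most $2$. If $\cC$ is not
contracted, then its general points are isolated in their fibers. So $\cC$ has
degree at most $B$ over its image, and gonality at most $2B$. If $\cC$ is
contracted, then the curves $\alpha(\cX)$ and $\beta(\cY)$ are translates of
each other. The degree of $\cC\to\cX$ is then at most the degree of $\beta$
onto its image, which is at most $B$. So $x$ has degree at most $6B$ on $\cC$.

\subsection{Proof of Theorem \ref{T:pol}}
For polynomials, $t$ can be chosen such that $\Phi,f_1,g_1$ are polynomials,
see \cite[Section 3.1]{KMS}. Again we assume $f=f_1$ and $g=g_1$. Linear
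changes of $t$ are absorbed by $\Phi$. If $\min(m,n)\le\exp(cd^7)$, then
Proposition \ref{P:small} gives (a). Otherwise the previous proof gives
$G,\chi,\alpha,\beta$ with $\delta=\deg(\alpha-\beta)\le\exp(cd^7)$. As
$\nu_\infty=\infty$, we have $A=\Gm$, and we may assume $t=\tau$ or
$t=\tau+1/\tau$.

Let $t=\tau$. Then $\cX$ and $\cY$ are rational, so $G$ is a torus. If
$\chi=\chi_0^k$, then $\chi_0(\alpha(x))$ is a $k$th root of $t$ in
$\CC(x)\cap\CC(y)$. Thus $\chi$ is a primitive character. For any basis
$\lambda_1,\lambda_2$ of the characters we get $f=u_1^ru_2^s$ and
$g=v_1^rv_2^s$, where $r,s$ are coprime, $u_i=\lambda_i\circ\alpha$ and
$v_i=\lambda_i\circ\beta$. It remains to choose the basis.

Let $\Pi_\alpha$ be the Newton polygon of the curve $\alpha(\cX)$, dilated by
the degree of $\alpha$ onto its image. Define $\Pi_\beta$ in the same way. By
Bernstein's theorem \cite{Be}, a curve in $\Gm^2$ meets a general translate of
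another one in as many points as the mixed area $\MV$ of their Newton polygons.
So
\[\delta=\MV(\Pi_\alpha,\Pi_\beta),\qquad
\deg(\lambda\circ\alpha)=\MV(\Pi_\alpha,[0,\lambda])\]
for each character $\lambda$, and likewise for $\beta$. If one of the polygons
is a segment, choose $\lambda_1$ parallel to it. Then
$\deg u_1\deg v_2+\deg u_2\deg v_1=\delta$. Otherwise $\Pi_\beta$ and
$\Pi_\alpha$ contain lattice triangles spanned by bases $\lambda_1,\lambda_2$
and $\mu_1,\mu_2$, respectively. Mixed area is monotone, so $\deg u_i$,
$\deg(\mu_j\circ\beta)$ and $\abs{\det(\lambda_i,\mu_j)}$ are at most $\delta$.
Hence $\deg v_i\le2\delta^2$, and no $u_i$ or $v_i$ is constant. In both cases
we obtain (c).

Let $t=\tau+1/\tau$. As $f^2-4$ is not a square, $\cX$ is a double cover of the
affine line with two punctures, and $\deg U=\deg f$. The same holds for $\cY$.
Since $G$ maps onto $\Gm$, it is not an abelian surface.

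Suppose that $G$ is a torus. Modulo constants, the units on $\cX$ form an
infinite cyclic group. Let $U_0$ be a generator whose norm to $\CC(x)$ is $1$.
Then $U=\pm U_0^{\pm r}$, and $U_0+1/U_0=u(x)$ for a polynomial $u$ of degree
$\deg U_0$. So $f=\pm D_r\circ u$. Similarly we get $V_0$ and
$g=\pm D_s\circ v$. The map $\alpha-\beta$ factors through $(U_0,V_0)$, so
$\deg u\deg v\le\delta$. This is (b).

Suppose that $G$ is an extension of an elliptic curve $E$ by $\Gm$. Then $G$ is
the complement of the zero section in a line bundle which has a rational
section $\varsigma$ with divisor $(P)-(O)$. We may assume that $\chi$ is the
$r$th power on $\Gm$ for some $r\ge1$. Then $\psi=\chi\circ\varsigma$ has
divisor $r(P)-r(O)$. Let $a$ and $b$ be the maps to $E$ induced by $\alpha$ and
$\beta$. After translating both $\alpha$ and $\beta$ by an element of
$\ker\chi$, neither $a$ nor $b$ is constant with value $O$ or $P$. Write
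$\alpha=\xi\cdot(\varsigma\circ a)$ and $\beta=\eta\cdot(\varsigma\circ b)$.
This gives the formulas for $U$ and $V$ in (d).

On the ruled surface $\bar G$, the two boundary sections are numerically
equivalent, with self-intersection $0$. The cycle $\alpha_*\bar\cX$ has
intersection number $\deg a$ with a fiber and $(\deg f)/r$ with a boundary
section. The analogous numbers for $\beta_*\bar\cY$ are $\deg b$ and
$(\deg g)/r$. General translates of the two cycles do not meet on the boundary.
Therefore
\begin{equation}\label{E:delta}
\delta=(\deg a\deg g+\deg b\deg f)/r,
\end{equation}
and we obtain (d).

We turn to the converse. The components of $D_r(X)=\pm D_s(Y)$ are images of
components of $z^r=\pm w^s$. So they are rational, and for $r=s$ they have
degree at most $2$. This bounds the gonality by $2B$ in (a) and by $B^2$ in
(b).

In (c), each component carries a function $w$ with $u_1(x)=w^sv_1(y)$ and
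$v_2(y)=w^ru_2(x)$. If $w$ is not constant, then it has degree at most $B$, by
B\'ezout's theorem on $\PP^1\times\PP^1$. If $w$ is constant, we use that some
$u_i$ has degree between $1$ and $B$. The equation containing it shows that $y$
has degree at most $B$.

In (d), define $G$ by the line bundle of $(P)-(O)$. The function
$w\cdot\varsigma(e)\mapsto w^r\psi(e)$ is a unit on $G$, hence a character
$\chi$ once $\psi$, $\xi$ and $\eta$ are suitably scaled. Define $\alpha$ and
$\beta$ as above. By \eqref{E:delta}, $\alpha-\beta$ is dominant of degree at
most $B$. Each component of $f_1(X)=g_1(Y)$ is the image of a component of
$U=V$, so the argument for the converse in Theorem \ref{T:rat} applies.

\subsection{Proof of Theorem \ref{T:dio}}
Enlarge $K$ so that all absolutely irreducible factors of $f(X)-g(Y)$ are
defined over $K$ and have a smooth $K$-rational point. One of them has
infinitely many points of degree at most $d$. By Frey's consequence \cite{Frey}
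of Faltings' theorem on subvarieties of abelian varieties, such a curve has
gonality at most $2d$. So Theorems \ref{T:pol} and \ref{T:rat} apply.

Conversely, gonality is the same over $\bar{\mathbb Q}$ and over $\CC$. So
some component has a nonconstant function of degree at most $6B^2$, defined
over a finite extension $K'$ of $K$. Its fibers over $\PP^1(K')$ give the
required solutions.
\begin{Remark}
The theorems do not give the exact list of equations for a fixed $d$, and the
bounds are presumably far too large. In Theorem \ref{T:rat} the exponential
loss arises only in Step 1 of Proposition \ref{P:main}. We do not know whether
$B$ can be taken polynomial in $d$.
\end{Remark}

\end{document}
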